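# Semisimplicity of the Duflo–Serganova functor on category 𝒪

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathfrak g$ be $\mathfrak{gl}(m|n)$ or $\mathfrak{osp}(M|2n)$. We prove that every Duflo–Serganova functor sends every simple highest weight module, with arbitrary complex highest weight, to a finite direct sum of simple modules. We determine the parities of the summands and express their multiplicities through Kazhdan–Lusztig numbers. Multiplicity one, which holds for finite-dimensional $\mathfrak{gl}(m|n)$-modules in rank one, fails in this generality.

## 1. Introduction

We work over $\mathbb C$. For odd $x\in\mathfrak g$ with $[x,x]=0$, the space $DS_x(M)=\ker x/\operatorname{im}x$ is a module over $\mathfrak g_x=DS_x(\mathfrak g)$. A module is *pure* if no simple module occurs in it together with its parity shift.

### Previous results

Heidersdorf and Weissauer [HW] computed $DS_x(L)$ for finite-dimensional simple $\mathfrak{gl}(n|n)$-modules and $x$ of rank one. It is semisimple and multiplicity free, and its parities obey a sign rule. Gorelik and Heidersdorf [GH] treated finite-dimensional $\mathfrak{osp}$-modules. Semisimplicity and purity are now known, by explicit computation, for finite-dimensional simple modules over all basic classical Lie superalgebras. The survey [GHSS, §1] asks for a conceptual proof.

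Less is known in infinite dimension. Coulembier and Serganova [CS] studied the vanishing of $DS_x$ on category $\mathcal O$. Hoyt, Penkov and Serganova [HPS] studied the induced map on Grothendieck groups. Schmidt [Sch] proved that unitarizable simple highest weight modules have simple or zero cohomology for a variant of the functor, in which $x$ is real and $x^2$ is semisimple. I know of no earlier semisimplicity theorem for general simple highest weight modules.

### Notation

Let $\mathbf s=(s_1,\dots,s_N)$ have $m$ entries $1$ and $n$ entries $-1$. It determines a Borel subalgebra $\mathfrak h\oplus\mathfrak n$ of
$$\mathfrak g=\mathfrak{gl}(m|n)\ \ (\text{type A}),\qquad \mathfrak{osp}(2m+1|2n)\ \ (\text{type B}),\qquad \mathfrak{osp}(2m|2n)\ \ (\text{type D}).$$
Here $\mathfrak h^*$ has an orthogonal basis $e_i$ with $(e_i,e_i)=s_i$, and the positive roots are:

- $e_i-e_j$ for $i<j$, in all types;
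- $e_i+e_j$ for $i<j$, and $2e_i$ for $s_i=-1$, in types B and D;
- $e_i$, in type B.

The $e_i$ of square $1$ are called $\varepsilon_1,\dots,\varepsilon_m$, and the others $\delta_1,\dots,\delta_n$. The *distinguished* sequence has all $\delta$'s first. Category $\mathcal O$ does not depend on the order of $\mathbf s$. Write $\mathfrak m$ for the nilradical opposite to $\mathfrak n$, and $\Lambda=\bigoplus\mathbb Ze_i$.

Put
$$z_i(\mu)=(\mu,e_i)+\tfrac12s_i+\sum_{j>i}s_j+\kappa,$$
where $\kappa=-\frac12$ in type D and $\kappa=0$ otherwise. This is $(\mu+\rho,e_i)$, up to a common constant in type A. Let $[a]=1$ if $a\in\mathbb Z_{<0}$ and $[a]=0$ otherwise. Define $\iota(\mu)\in\mathbb Z/2$ by
$$\iota=\sum_{i<j}[z_i-z_j]\quad(\text A),\qquad \iota=\sum_{i<j}\big([z_i-z_j]+[z_i+z_j]\big)+{\sum_i}'[2z_i]\quad(\text{B, D}).$$
The last sum runs over $s_i=1$ in type B and over $s_i=-1$ in type D.

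The *sign* of a class of superparity $p$ in $H_i(\mathfrak m,M)_\mu$ is $i+p+\iota(\mu)\in\mathbb Z/2$. We say that $M$ *has sign* $\sigma$ if all its nonzero homogeneous classes do. Finally, put $p(\mu,\lambda)=\dim H_*(\mathfrak m,L(\lambda))_\mu$.

### Results

**Theorem A.** *For each type and each sequence $\mathbf s$, every simple module in $\mathcal O$ has a sign.*

Consequently $p(\mu,\lambda)$ is the absolute value of the coefficient of the Verma character $\operatorname{ch}\Delta(\mu)$ in $\operatorname{ch}L(\lambda)$. For $\mathfrak{gl}(m|n)$ this parity vanishing is known: see [BLW], [CS, §3.1], and [CMW] for nonintegral weights. For $\mathfrak{osp}$, character formulas for integer and half-integer weights are in [BW, Ba], but I have not found the parity statement in this generality.

The main result is the following. Signs and highest weights in it refer to distinguished sequences.

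**Theorem B.** *Let $L$ be any simple module in $\mathcal O$, with highest weight $\lambda\in\mathfrak h^*$. Let $x$ be any odd element with $[x,x]=0$.*

1. *$DS_x(L)$ is a finite direct sum of simple highest weight modules, and it is pure.*
2. *Up to conjugation by $\exp\mathfrak n_{\bar0}$, we have $x=x_1+\dots+x_r$, where the $x_k$ are root vectors for isotropic roots involving disjoint pairs of coordinates. For a suitable numbering,*
$$DS_x(L)\cong DS_{x_r}\cdots DS_{x_1}(L).$$
3. *For such $x$, every summand has sign $\operatorname{sign}(L)+\theta$, where $\theta$ depends only on $x$ and $\lambda+\Lambda$. If $\lambda$ is integral for $\mathfrak g_{\bar0}$, then $\theta=0$.*
4. *Let $x$ be a root vector for $\beta=\pm\varepsilon_i-\delta_j$ or for $-\beta$. Let $d(\lambda')$ be the multiplicity of $L(\lambda')$ in $DS_x(L)$, up to parity. For a weight $\mu'$ of $\mathfrak g_x$, let $\mu'\langle a\rangle$ have $z$-coordinates $a$ at $\delta_j$, $\pm a$ at $\varepsilon_i$, and those of $\mu'$ elsewhere. If $\mu'\langle a\rangle\in\lambda+\Lambda$ and $\operatorname{Re}a\gg0$, then*
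$$\sum_{\lambda'}d(\lambda')\,p_{\mathfrak g_x}(\mu',\lambda')=p_{\mathfrak g}(\mu'\langle a\rangle,\lambda).$$
*This unitriangular system determines all the $d(\lambda')$.*

**Proposition C.** *There are a simple highest weight $\mathfrak{gl}(11|1)$-module $L$ and a root vector $x$ such that $DS_x(L)$ is not multiplicity free.*

The proofs do not use the finite-dimensional theorems. They therefore also answer the question of [GHSS] for $\mathfrak{gl}$ and $\mathfrak{osp}$. The exceptional superalgebras are not treated.

Several methods come from elsewhere. Section 4 adapts parity arguments of [CPS, JMW]. The differential $y+tx$ in Section 5 is a one-parameter form of the Dirac operator of [HW]. Alternating odd reflections with super duality is the strategy of [CLW1, CLW2]. Section 7 uses Arkhipov's twisting functors; see [AS, CM].

## 2. Preliminaries

Besides standard facts on $\mathcal O$ and Lie algebra homology, Theorems A and B use three published results.

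**(I1)** For a reductive Lie algebra and any complex weight $\lambda$, $H_i(\mathfrak m,L(\lambda))_\mu\neq0$ implies $i\equiv\iota(\mu)-\iota(\lambda)\pmod 2$. Here $\iota(\mu)$ counts the positive roots $\alpha$ with $\langle\mu+\rho,\alpha^\vee\rangle\in\mathbb Z_{<0}$. This is Kazhdan–Lusztig parity vanishing [BB, BK], extended to singular and nonintegral weights by [So1, So2]. It is Theorem A for $n=0$.

**(I2)** Tensor powers of the natural $\mathfrak{gl}(k|1)$-module $V$ are semisimple, and their simple summands are the Schur modules $S_\nu(V)$ (Sergeev, Berele–Regev; see [CW, Ch. 3]). The same holds for $V^*$.

**(I3)** Weights with the same central character have the same power sums $\sum_is_iz_i^k$, for all $k$ in type A and all even $k$ in types B and D [CW, Ch. 2]. By polynomial interpolation, they have the same sum $\sum_is_i\varphi(z_i)$ for every function $\varphi$, assumed even in types B and D.

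**Heights.** Each module considered has its weights in one coset of $\Lambda$. Fix $\mathbb Q$-linearly independent reals $c_1>\dots>c_N>0$, and put $\operatorname{ht}(\sum\nu_ie_i)=\sum c_i\operatorname{Re}\nu_i$. In a module in $\mathcal O$, the weight spaces of height at least any given $c$ span a finite-dimensional space.

**Complexes.** We use the derived category of weight modules with even morphisms. Let $\mathcal D^-$ and $\mathcal D^b$ consist of the complexes whose cohomology modules lie in $\mathcal O$ and are bounded above, respectively bounded. Let $\vee$ be the usual duality, which fixes simple modules, and put $\nabla(\mu)=\Delta(\mu)^\vee$. A complex is *semisimple* if it is isomorphic to a finite sum of shifted simple modules.

For a complex $B$, let $C(\mathfrak m,B)=S(\Pi\mathfrak m)\otimes B$ be the total chain complex, graded cohomologically. Write $H(\mathfrak m,B)$ for its cohomology. The *total parity* of a class is its degree plus its superparity, and its sign is its total parity plus $\iota$. This defines signs of complexes. Both $\Pi$ and $[1]$ change the sign.

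We use the standard identifications
$$\operatorname{Hom}(B,\Pi^p\nabla(\mu)[j])=\big(H^{-j}(\mathfrak m,B)_{\mu,p}\big)^*,\qquad H^i(\mathfrak n,M)_\mu=H_i(\mathfrak m,M^\vee)_\mu^*.\tag{2.1}$$
For $B\in\mathcal D^-$, each $H^j(\mathfrak m,B)$ is finite-dimensional, since modules in $\mathcal O$ are finitely generated over the Noetherian algebra $U(\mathfrak m)$.

If $\mu$ has maximal height in $H(A)$, where $A\in\mathcal D^b$, then $H(\mathfrak m,A)_\mu=H(A)_\mu$. By (2.1) and duality, each homogeneous vector in $H(A)_\mu$ comes from a map of a shifted $\Delta(\mu)$ to $A$. Likewise, each homogeneous functional on $H(A)_\mu$ comes from a map of $A$ to a shifted $\nabla(\mu)$.

**Lemma 2.1.**

(a) *If $s_i\ne s_{i+1}$ and $z_i=z_{i+1}$, deleting these two coordinates preserves the other $z_j$ and preserves $\iota$.*

(b) *Suppose $s_i\ne s_{i+1}$. Replace $\mu$ by $\mu+e_{i+1}-e_i$, and then exchange $e_i$ and $e_{i+1}$ in the order. This exchanges $z_i$ and $z_{i+1}$. It changes $\iota$ exactly when $z_i-z_{i+1}\in\mathbb Z\setminus\{0\}$.*

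(c) *For the distinguished sequence with $m\geq1$, the dot reflection in an even simple root $\gamma$ changes $\iota(\mu)$ exactly when $\langle\mu+\rho,\gamma^\vee\rangle\in\mathbb Z\setminus\{0\}$.*

(d) *In type D with $s_N=1$, the symmetry $e_N\mapsto-e_N$ preserves $\iota$.*

*Proof.* In (a), each term involving a third index occurs twice. In types B and D, the term $[z_i+z_{i+1}]$ cancels the one term of $\sum'$ belonging to the pair. The other parts follow by substitution, since $[a]+[-a]=1$ exactly for nonzero integers $a$. ∎

**The Duflo–Serganova complex.** For an isotropic root $\beta$, choose nonzero $x\in\mathfrak g_\beta$ and $y\in\mathfrak g_{-\beta}$, and put $h=[x,y]$. Let $\mathfrak g'\subset\mathfrak g$ be obtained by deleting the two coordinates of $\beta$. Primes refer to $\mathfrak g'$.

The operator $x$ is acyclic on every nonzero eigenspace of $h$. The orthogonal complement of $\mathfrak g'$ is the sum of such eigenspaces and a copy of $\mathfrak{gl}(1|1)$. It is therefore acyclic, and $\mathfrak g_x=\mathfrak g'$.

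Put $K=\ker(h|_M)$. In the two deleted coordinates, the weights of $K$ have the form $(t_0+q)\beta$ with $q\in\mathbb Z$. This gives a $\mathfrak g'$-stable grading $K=\bigoplus K^q$. Let $K_\beta(M)$ be the complex with terms $\Pi^qK^q$ and differential $x$. Its cohomology, graded by total parity, is $DS_x(M)$.

Changing $t_0$ shifts $K_\beta(M)$ by a power of $\Pi[1]$. This does not affect signs, and we ignore it. The functor $K_\beta$ extends to bounded complexes and preserves triangles. For simple $L$ we have $K_{-\beta}(L)\cong K_\beta(L)^\vee$.

## 3. Finite length

**Lemma 3.1.** *If $M\in\mathcal O$ and $\beta$ is isotropic, then $K_\beta(M)\in\mathcal D^b(\mathfrak g')$.*

*Proof.* The quadratic Casimir $\Omega_{\mathfrak g}$ acts on $DS_x(M)$ as $\Omega_{\mathfrak g'}$, as in [HW]. Indeed, their difference comes from an $x$-closed tensor in the acyclic complex $\mathfrak g'^\perp\otimes\mathfrak g'^\perp$.

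Let $\beta=\pm\varepsilon_i\pm\delta_j$. Let $\mathfrak k$ be the subalgebra $\mathfrak{gl}(1|n)$ or $\mathfrak{osp}(2|2n)$ on the coordinates $\varepsilon_i,\delta_1,\dots,\delta_n$. In the same way, $\Omega_{\mathfrak k}$ acts on $DS_x(M)$ as the Casimir of $\mathfrak k'=\mathfrak{gl}(0|n-1)$ or $\mathfrak{osp}(0|2n-2)$.

Grade $\mathfrak k=\mathfrak k_{-1}\oplus\mathfrak k_0\oplus\mathfrak k_1$ by the $\varepsilon_i$-coordinate. On $\mathfrak k_1$-invariant vectors with $\varepsilon_i$-coordinate $t$, the operator $\Omega_{\mathfrak k}$ acts as $f(t)+Z$. Here $f$ is a monic quadratic polynomial and $Z$ is central in $U(\mathfrak g_{\bar0})$. The element $Z$ has finitely many eigenvalues on $M$.

Any eigenvector of $\Omega_{\mathfrak k}$ can be moved to a nonzero $\mathfrak k_1$-invariant one by at most $\dim\mathfrak k_1$ elements of $\mathfrak k_1$. Hence the eigenvalues of $\Omega_{\mathfrak k}$ in $\varepsilon_i$-coordinate $t$ have the form $f(t+k)+c$, with $(k,c)$ in a fixed finite set.

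Let $v$ be an $\mathfrak n'$-singular weight vector in an $(\mathfrak h+\mathfrak g')$-subquotient of $DS_x(M)$. Let $t$ be its $\varepsilon_i$-coordinate, and let $\nu_l$, $l\ne j$, be its $\delta_l$-coordinates. Then $\Omega_{\mathfrak k'}$ acts on $v$ by $-\sum\nu_l^2$ plus linear terms. So $t^2+\sum\nu_l^2$ equals one of finitely many affine functions of $(t,\nu)$.

Imaginary parts are fixed on a coset of $\Lambda$. Taking real parts therefore leaves finitely many values of $t$ and the $\nu_l$. The condition $hv=0$ determines the $\delta_j$-coordinate. Since $\Omega_{\mathfrak g}$ has finitely many eigenvalues on $M$, the same argument with $\Omega_{\mathfrak g'}$ bounds the remaining $\varepsilon$-coordinates.

Thus the weight of $v$ lies in a fixed finite set. Every nonzero subquotient contains such a vector, and weight spaces are finite-dimensional. So $DS_x(M)$ has finite length, with highest weight composition factors. ∎

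## 4. A criterion for semisimplicity

**Lemma 4.1.** *If $B\in\mathcal D^-$ has sign $\sigma$ and $A\in\mathcal D^b$ has sign $\sigma+1$, then $\operatorname{Hom}(B,A^\vee)=0$.*

*Proof.* Suppose $H(A)$ lies in degrees at most $b$. Choose $c$ below the heights of all weights of $\bigoplus_{i\ge-b}H^i(\mathfrak m,B)$.

We claim that $\operatorname{Hom}(B,N[j])=0$ for $j\le b$ and every $N\in\mathcal O$ whose weights have height less than $c$. This is clear for $j\ll0$. For the inductive step we may take $N$ simple and embed it in its dual Verma module $\nabla$. In the exact sequence
$$\operatorname{Hom}(B,(\nabla/N)[j-1])\to\operatorname{Hom}(B,N[j])\to\operatorname{Hom}(B,\nabla[j]),$$
the outer terms vanish by induction and by (2.1). This proves the claim.

Choose a class of maximal height in $H(A)$ and complete the corresponding map to a triangle $\Delta\to A\to A_1$, where $\Delta$ is a shifted Verma module. Then $H(\mathfrak m,A_1)$ is $H(\mathfrak m,A)$ modulo this class. So $A_1$ has sign $\sigma+1$, and its cohomology still lies in degrees at most $b$. By (2.1), $\operatorname{Hom}(B,\Delta^\vee)=0$. Hence $\operatorname{Hom}(B,A_1^\vee)$ surjects onto $\operatorname{Hom}(B,A^\vee)$.

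After finitely many such steps all heights are less than $c$, and the claim applies. ∎

**Lemma 4.2.** *Assume Theorem A for the given sequence. Let $K\in\mathcal D^b$ have sign $\sigma$. Suppose there is a triangle $K^\vee\to B\to B'\to K^\vee[1]$ with $B,B'\in\mathcal D^-$ of sign $\sigma$. Then $K$ is semisimple. In particular, this holds if $K$ and $K^\vee$ both have sign $\sigma$.*

*Proof.* Let $L$ be a shifted simple module of sign $\sigma$, and let $\Delta\to L\to\nabla$ be the equally shifted canonical maps. The long exact homology sequence shows that $\operatorname{rad}\Delta$ has sign $\sigma+1$. Its dual is $\nabla/L$. By Lemma 4.1, every map to $\nabla$ from a complex in $\mathcal D^-$ of sign $\sigma$ factors through $L$.

So $K$ has this factorization property. The complex $K^\vee$ has it too: a map $K^\vee\to\nabla$ extends to $B$, because $\operatorname{Hom}(B'[-1],\nabla)=0$. The property passes to direct summands.

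Let $K_1$ be a nonzero summand of $K$. A weight of maximal height in $H(K_1)$ gives maps $\Delta\to K_1\to\nabla$ with nonzero composite, and the corresponding $L$ has sign $\sigma$. The second map factors through $L$. By duality, so does the first. The resulting composite $L\to K_1\to L$ is nonzero, so $L$ splits off $K_1$. Induction on the length of the cohomology finishes the proof. ∎

**Lemma 4.3.** *A map $A\to A'$ of semisimple complexes that is injective on $H(\mathfrak m,-)$ is split injective.*

*Proof.* Let $L$ be a shifted simple summand of $A$. Its highest weight class has nonzero image in $H(\mathfrak m,L')$ for some shifted simple summand $L'$ of $A'$. This class lies in the image of the natural map $H(L)\to H(\mathfrak m,L)$. Hence the component $L\to L'$ is nonzero on cohomology, and so is an isomorphism. Split off this component and use induction. ∎

## 5. Simple isotropic roots

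Let $\beta=e_{i+1}-e_i$ with $s_i\ne s_{i+1}$. Write $\mathfrak m=\mathbb Cx\ltimes\mathfrak u$. Then $y$ normalizes $\mathfrak u$, and $\tilde{\mathfrak m}=\mathbb Cy\ltimes\mathfrak u$ belongs to the sequence $\tilde{\mathbf s}$ obtained by exchanging the two entries.

For a bounded complex $M$ in $\mathcal O$ and a weight $\mu$, put
$$C_j=C(\mathfrak u,M)_{\mu+j\beta},\qquad C=\bigoplus_{j\in\mathbb Z}C_j .$$
The space $C$ is finite-dimensional. Indeed, $M$ is finitely generated over $U(\mathfrak u)$, and some linear form vanishes on $\beta$ and is negative on all roots of $\mathfrak u$.

The differential $\partial$ of $C$ anticommutes with $x$ and $y$. The factorization $S(\Pi\mathfrak m)=S(\Pi\mathbb Cx)\otimes S(\Pi\mathfrak u)$ and its analogue for $\tilde{\mathfrak m}$ give
$$H(\mathfrak m,M)_{\mu+j\beta}=H(C_{\le j},\partial+x),\qquad H(\tilde{\mathfrak m},M)_{\mu+j\beta}=H(C_{\ge j},\partial+y).\tag{5.1}$$
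The truncations are quotient complexes, and the identifications preserve total parity.

**Lemma 5.1.** *Suppose $(\mu,\beta)=0$, and put $\mu'=\mu|_{\mathfrak h'}$. Define $C'\subset C$ by using $\mathfrak m'$ in place of $\mathfrak u$. The inclusion is a quasi-isomorphism for both $\partial+x$ and $\partial+y$. For $j\gg0$ there is a sign-preserving isomorphism*
$$H(\mathfrak m',K_\beta M)_{\mu'}\cong H(\mathfrak m,M)_{\mu+j\beta}.$$

*Proof.* We have $\mathfrak u=\mathfrak m'\oplus\mathfrak w$, where $h$ is invertible on $\mathfrak w$. So $\mathfrak w$ is acyclic for $x$ and for $y$. In characteristic zero the same holds for $S^k(\Pi\mathfrak w)$, $k>0$, and for its tensor product with any module. Filtering $C/C'$ by the degree for $\partial$ proves the first assertion.

By definition, $H(C',\partial+x)=H(\mathfrak m',K_\beta M)_{\mu'}$. For $j\gg0$ we have $C_{\le j}=C$. Now use (5.1) and Lemma 2.1(a). ∎

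**Proposition 5.2.** *Assume Theorem A for $\mathfrak g'$ with its induced sequence. Let $L$ be simple, with sign $\sigma$ for $\mathbf s$. Then $K_{\pm\beta}(L)$ are semisimple of sign $\sigma$, and $L$ has a sign for $\tilde{\mathbf s}$.*

*Proof.* Take $M=L$. In Steps 1–3 let $(\mu,\beta)=0$, and call the total parity $\sigma+\iota(\mu')$ *good*.

*Step 1: a two-parameter complex.* Let the operators act on the linear dual $C^*$ by transposition. Put
$$P=H\big(C^*[\xi,\eta],\ \partial+\xi x+\eta y\big),$$
where $\xi,\eta$ commute and have even total parity. Give them cochain degree $1$. Then $P$ is a graded $\mathbb C[\xi,\eta]$-module whose degrees are bounded below.

There is a second grading, in which $C_j^*$, $\xi$, $\eta$ have weights $j$, $1$, $-1$. The weight $j$ parts of $C^*[\xi]$ and $C^*[\eta]$ are dual to the two complexes in (5.1). In particular, $H(C^*[\xi])$ is good.

There are exact sequences
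$$0\to P/\eta P\to H(C^*[\xi])\to\Pi\ker(\eta|_P)\to0,\tag{5.2}$$
$$0\to P/\xi P\to H(C^*[\eta])\to\Pi\ker(\xi|_P)\to0,\tag{5.3}$$
where $\Pi$ changes total parity. By (5.2) and the graded Nakayama lemma, $P$ is good. The last term of (5.2) then has the wrong parity, so $\eta$ is injective on $P$.

*Step 2: semisimplicity.* By Lemma 5.1, $K_\beta(L)$ has sign $\sigma$. Form the complex of $\mathfrak g'$-modules
$$B=\bigoplus_{k\ge0}K\,t^{-k},\qquad d=y+tx,\qquad t\cdot t^0=0,$$
with $\Pi^qK^qt^{-k}$ in degree $-q-2k$. There is an exact sequence
$$0\to K_{-\beta}(L)\to B\xrightarrow{\,t\,}B[2]\to0.\tag{5.4}$$
The $\mathfrak h'$-weight spaces of $K$ are finite-dimensional, so $B$ is bounded above in each weight. Lemma 3.1 and descending induction in the long exact sequence of (5.4) give $B\in\mathcal D^-(\mathfrak g')$.

Filter by powers of $t$ and apply Lemma 5.1. This gives
$$H(\mathfrak m',B)_{\mu'}=H\big(C[t^{-1}],\ \partial+y+tx\big).$$
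The graded dual of the complex on the right is the weight zero part of $C^*[\xi,\eta^{\pm1}]$. The identification sends $c\,t^k$ to $c\,\eta^j(\xi\eta)^k$ for $c\in C_j^*$. Its cohomology is a summand of $P[\eta^{-1}]$, hence is good.

So $B$ has sign $\sigma$. Since $K_{-\beta}(L)=K_\beta(L)^\vee$, Lemma 4.2 applies to (5.4). Thus $K_\beta(L)$ is semisimple of sign $\sigma$. Its dual $K_{-\beta}(L)$ is then also semisimple of sign $\sigma$.

*Step 3: the reflected Borel, when $(\mu,\beta)=0$.* By Step 2 and Lemma 5.1, $H(C,\partial+y)$ is good. Hence $H(C^*[\eta])[\eta^{-1}]$ is good.

By (5.3), the part of $H(C^*[\eta])$ of the wrong parity is $\Pi\ker(\xi|_P)$. It vanishes after inverting $\eta$, and $\eta$ is injective on it. So it is zero. By (5.1) and Lemma 2.1(a), all classes in $H(\tilde{\mathfrak m},L)_{\mu+j\beta}$ have sign $\sigma$.

*Step 4: the reflected Borel, when $(\mu,\beta)\ne0$.* Now $h$ acts on $C$ by a nonzero scalar, so $C=xC\oplus yC$ as a $\partial$-complex. By (5.1),
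$$H(\mathfrak m,L)_\mu=H(yC_1,\partial),\qquad H(\tilde{\mathfrak m},L)_{\mu+\beta}=H(xC_0,\partial).$$
The map $x:yC_1\to xC_0$ is an isomorphism that changes total parity.

If the weights of $L$ pair integrally with $\beta$, then $\iota$ changes as well, by Lemma 2.1(b). Together with Step 3, this shows that $L$ has sign $\sigma$ for $\tilde{\mathbf s}$. Otherwise $\iota$ does not change and $(\mu,\beta)=0$ never occurs, so $L$ has sign $\sigma+1$. ∎

## 6. Proof of Theorem A

We use induction on $n$, for all $m$ and all sequences at once. The case $n=0$ is (I1). By Proposition 5.2 we may exchange adjacent entries, so it suffices to treat $\mathbf s=(-1,\mathbf t)$.

Write $\delta=e_1$, and let $L=L(\lambda)$ have an even highest weight vector. Let $\mu$ be a weight of $H(\mathfrak m,L)$. Write
$$\lambda=-c\delta+\lambda_{\mathbf t},\qquad \mu=-(c+d)\delta+\mu_{\mathbf t},\qquad d\in\mathbb Z_{\ge0}.$$
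Fix $k>d$. Let $\mathfrak g^\flat$ belong to the sequence $(1^k,\mathbf t)$, with new coordinates $\varepsilon_1,\dots,\varepsilon_k$. Theorem A holds for $\mathfrak g^\flat$ by induction. Put
$$\lambda^\flat=c\sum_{a=1}^k\varepsilon_a+\lambda_{\mathbf t},\qquad \mu^\flat=c\sum_{a=1}^k\varepsilon_a-\sum_{a=k-d+1}^k\varepsilon_a+\mu_{\mathbf t}.$$
We prove two statements:
$$H_i(\mathfrak m,L)_\mu\cong\Pi^dH_i(\mathfrak m^\flat,L(\lambda^\flat))_{\mu^\flat},\tag{6.1}$$
$$\iota(\mu)+\iota(\mu^\flat)=d+\iota(\lambda)+\iota(\lambda^\flat).\tag{6.2}$$
Together they show that $L$ has sign $\iota(\lambda)$.

**Proof of (6.1).** This is a special case of the super duality argument of [CLW1]. The sequences $(1^k,-1,\mathbf t)$ and $(-1,1^k,\mathbf t)$ define two Borel subalgebras of one superalgebra. Both lie in a parabolic subalgebra with Levi factor $\mathfrak{gl}(k|1)\oplus\mathfrak h_{\mathbf t}$. Let $\mathfrak v$ be its opposite nilradical. Let $\hat L$ be the simple quotient of the module induced from the character $c(\sum\varepsilon_a-\delta)+\lambda_{\mathbf t}$.

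As a $\mathfrak{gl}(k|1)$-module, $\mathfrak v$ is a sum of copies of $\mathbb C$, $V^*$ and $\Lambda^2V^*$, up to parity. By (I2), the part of $H_i(\mathfrak v,\hat L)$ of $\mathfrak h_{\mathbf t}$-weight $\mu_{\mathbf t}$ has the form
$$\mathbb C_{c(\sum\varepsilon_a-\delta)}\otimes\bigoplus_\nu S_\nu(V^*)\otimes W_\nu$$
for multiplicity superspaces $W_\nu$.

First take the weights whose $\varepsilon_a$-coordinates all have their maximal value $c$. The top part of a simple highest weight module for a parabolic grading is simple over the Levi factor. So this operation turns $\hat L$ into $L$, and $C(\mathfrak v,\hat L)$ into $C(\mathfrak m,L)$. The weight $-d\delta$ occurs in $S_\nu(V^*)$ only for $\nu=(1^d)$, where it has multiplicity one and parity $d$. Hence the left side of (6.1) is $\Pi^dW_{(1^d)}$.

Next take instead the weights whose $\delta$-coordinate has its maximal value $-c$. This turns $\hat L$ into $L(\lambda^\flat)$, $\mathfrak v$ into $\mathfrak v\cap\mathfrak g^\flat$, and $S_\nu(V^*)$ into $S_\nu((\mathbb C^k)^*)$. Apply the Hochschild–Serre spectral sequence to $\mathfrak v\cap\mathfrak g^\flat\subset\mathfrak m^\flat$. The weight $\mu^\flat$ is $\mathfrak{gl}(k)$-dominant, so by Kostant's theorem only $\mathfrak{gl}(k)$-highest weight classes contribute. Hence $H_i(\mathfrak m^\flat,L(\lambda^\flat))_{\mu^\flat}=W_{(1^d)}$.

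**Proof of (6.2).** Put $w_j=c+\sum_lt_l+\kappa-\frac12+j$ for $0\le j\le k$. The first $z$-coordinate of $\mu$ is $w_d$. The first $k$ coordinates of $\mu^\flat$ are the $w_j$ with $j\ne d$, in decreasing order. The remaining coordinates $z_l$ of the two weights agree.

Put $\varphi(z)=\sum_j[w_j-z]$ in type A, and $\varphi(z)=\sum_j([w_j-z]+[w_j+z])$ in types B and D. Below, "const" denotes a quantity that is the same for $\mu$ and for $\lambda$, where $\lambda$ has $d=0$.

By (2.1), $\mu$ and $\lambda$ have the same central character. So (I3) gives $\sum_l\varphi(z_l)=\varphi(w_d)+\text{const}$.

In type A we obtain $\iota(\mu)+\iota(\mu^\flat)\equiv\sum_l\varphi(z_l)=d+\text{const}$.

In types B and D, the sum $\iota(\mu)+\iota(\mu^\flat)$ has three contributions modulo 2 and constants:

- The terms $\sum_l\varphi(z_l)$ contribute $d+\sum_j[w_j+w_d]$.
- The pairs among the first $k$ coordinates of $\mu^\flat$ contribute $\sum_{j\ne d}[w_j+w_d]$.
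- The sums $\sum'$ contribute $[2w_d]$, in either type.

Their sum is $d$ modulo 2. This proves (6.2) and Theorem A. ∎

## 7. Arbitrary isotropic roots

From now on the sequence is distinguished. Let $\beta=\pm\varepsilon_i-\delta_j$.

If $-\beta$ is simple, Section 5 applies. For $-\beta=\delta_n+\varepsilon_1$ in $\mathfrak{osp}(2|2n)$, use the symmetry of Lemma 2.1(d).

Otherwise, choose an even simple root $\gamma$ as follows.

| $-\beta$ | $\gamma$ |
|---|---|
| $\delta_j\pm\varepsilon_i$, $j<n$ | $\delta_j-\delta_{j+1}$ |
| $\delta_n-\varepsilon_i$, $i>1$ | $\varepsilon_{i-1}-\varepsilon_i$ |
| $\delta_n+\varepsilon_i$, $i<m$ | $\varepsilon_i-\varepsilon_{i+1}$ |
| $\delta_n+\varepsilon_m$ | $\varepsilon_m$ (type B), $\varepsilon_{m-1}+\varepsilon_m$ (type D) |

In each case $\langle\beta,\gamma^\vee\rangle<0$, and $\beta-\gamma$ is not a root. Let $\tau$ be the reflection in $\gamma$, lifted to an inner automorphism, and let $E,F$ be the root vectors of the corresponding $\mathfrak{sl}_2$-triple.

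The root $\tau\beta$ is negative and has greater height than $\beta$. The automorphism $\tau$ identifies the algebras $\mathfrak g'$ for $\beta$ and for $\tau\beta$. This identification preserves positive roots and $\iota$, using Lemma 2.1(d) in the last case.

For $M\in\mathcal O$ on which $F$ is injective, let $M_F$ be the Ore localization and put $Q=M_F/M$. Let $TM$ be $Q$ twisted by $\tau$. Then $TM\in\mathcal O$, since its restriction to $\mathfrak g_{\bar0}$ is given by the classical twisting functor [AS].

**Lemma 7.1.** *Let $M$ be a bounded complex of such modules, and put $k=\langle\mu,\gamma^\vee\rangle$. There are isomorphisms, preserving total parity,*
$$K_\beta(M)\cong K_{\tau\beta}(TM)[-1],\tag{7.1}$$
$$H(\mathfrak m,M)_\mu\cong H(\mathfrak m,TM)_{\tau\cdot\mu}\qquad\text{if }k\notin\mathbb Z_{\ge0},\tag{7.2}$$
$$H(\mathfrak m,M^\vee)_\mu\cong H(\mathfrak m,(TM)^\vee)_{\tau\cdot\mu}\qquad\text{if }k\notin\mathbb Z_{\le-2}.\tag{7.3}$$

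*Proof.* We have $[x,F]=0$, and $[x,[y,F]]=[h,F]$ is a nonzero multiple of $F$. So $F$ is both invertible and null-homotopic on $(M_F,x)$. Hence $K_\beta(M_F)$ is acyclic, which gives (7.1).

We need a fact about $\mathfrak{sl}_2$. On a lowest weight module of lowest weight $k-2l$, the operator $FE$ acts in weight $k$ by $-(l+1)(k-l)$. So on any locally $F$-nilpotent weight module, $FE$ is invertible in weight $k\notin\mathbb Z_{\geq0}$. Symmetrically, on any locally $E$-nilpotent weight module, $EF$ is invertible in weight $k+2$ if $k\notin\mathbb Z_{\le-2}$.

For a complex $X$ of $(\mathfrak h+\mathfrak{sl}_2)$-modules, put
$$f(X)=\operatorname{cone}(F:X_{\mu+\gamma}\to X_\mu),\qquad e(X)=\operatorname{cone}(E:X_\mu\to X_{\mu+\gamma}).$$
Write $\mathfrak m=\mathbb CF\ltimes\mathfrak r$, and put $X=C(\mathfrak r,M)$ and $Y=C(\mathfrak r,Q)$. Since $F$ is bijective on $C(\mathfrak r,M_F)$, we have $f(X)\cong f(Y)[-1]$.

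The two sides of (7.2) are the cohomologies of $f(X)$ and $e(Y)$, because $\tau(\tau\cdot\mu)=\mu+\gamma$. If $k\notin\mathbb Z_{\ge0}$, then $Y_{\mu+\gamma}=EY_\mu\oplus\ker F$. So $f(Y)[-1]$ and $e(Y)$ are both quasi-isomorphic to $\ker F$. This proves (7.2).

For (7.3), write $\mathfrak n=\mathbb CE\ltimes\mathfrak r^+$. Now let $X$ and $Y$ be the cochain complexes of $\mathfrak r^+$ with values in $M$ and $Q$. Then $H^*(\mathfrak n,M)_\mu$ is computed by $e(X)[-1]$, and $H^*(\mathfrak n,TM)_{\tau\cdot\mu}$ by $f(Y)[-1]\cong f(X)$. If $k\notin\mathbb Z_{\le-2}$, then $X_\mu=\ker E\oplus FX_{\mu+\gamma}$, and both complexes are quasi-isomorphic to $\ker E$. Apply (2.1). ∎

For a coset $\Xi$ of $\Lambda$, define $\theta(\beta,\Xi)\in\mathbb Z/2$ recursively. It is $0$ if $-\beta$ is simple. Otherwise it is $\theta(\tau\beta,\tau\Xi)$ if $\langle\Xi,\gamma^\vee\rangle\subset\mathbb Z$, and $\theta(\tau\beta,\tau\Xi)+1$ if not.

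**Lemma 7.2.** *Let $M$ be a bounded complex in $\mathcal O$ with weights in $\Xi$. If $\mu'\langle a\rangle\in\Xi$ and $\operatorname{Re}a\gg0$, there is an isomorphism*
$$H(\mathfrak m',K_\beta M)_{\mu'}\cong H(\mathfrak m,M)_{\mu'\langle a\rangle}$$
*that changes signs by $\theta(\beta,\Xi)$. If no $a$ satisfies $\mu'\langle a\rangle\in\Xi$, the left side is zero.*

*Proof.* The last assertion holds because the weights of $\ker h$ are orthogonal to $\beta$. If $-\beta$ is simple, the isomorphism is Lemma 5.1.

Otherwise, replace $M$ by a truncated projective resolution, so that $F$ is injective on its terms. Since $\mu'\langle a+1\rangle=\mu'\langle a\rangle+\beta$, the hypothesis of (7.2) holds for large $\operatorname{Re}a$. The weight $\tau\cdot\mu'\langle a\rangle$ is the corresponding inserted weight for $\tau\beta$.

Combine (7.2), the statement for $\tau\beta$ and $TM$, and (7.1). By Lemma 2.1(c), the first step changes signs exactly in the integral case. The last step always changes signs. This gives the stated shift. ∎

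**Proposition 7.3.** *If $L$ is simple of sign $\sigma$, with weights in $\Xi$, then $K_{\pm\beta}(L)$ are semisimple of sign $\sigma+\theta(\beta,\Xi)$.*

*Proof.* By duality it suffices to treat $K_\beta(L)$. Lemma 7.2 gives its sign. We prove semisimplicity by induction on $\operatorname{ht}(-\beta)$, starting from Proposition 5.2.

Call a module *$\gamma$-finite* if $F$ is locally nilpotent on it. If the simple module $L$ is not $\gamma$-finite, then $F$ is injective on it.

*Case 1: $L$ is $\gamma$-finite.* Then $\tau$ acts on $L$, so $K_\beta(L)\cong K_{\tau\beta}(L)$.

*Case 2: $\langle\Xi,\gamma^\vee\rangle\not\subset\mathbb Z$.* By (7.2) and (7.3), both $TL$ and $(TL)^\vee$ have sign $\sigma$. So $TL$ is semisimple by Lemma 4.2. Apply (7.1) and induction.

*Case 3: $\langle\Xi,\gamma^\vee\rangle\subset\mathbb Z$ and $F$ is injective on $L$.* We first construct an exact sequence
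$$0\to U\to TL\to L\to0\tag{7.4}$$
with $U$ $\gamma$-finite. Let characters record both parities. The character of $L_F$ is invariant under translation by $\gamma$, hence under $\tau$. Therefore
$$\operatorname{ch}TL-\operatorname{ch}L=\operatorname{ch}L_F-\tau\operatorname{ch}L-\operatorname{ch}L$$
is $\tau$-invariant.

No nonzero combination of characters of non-$\gamma$-finite simple modules is $\tau$-invariant. Otherwise its weight of maximal height would be $\gamma$-dominant, and the corresponding simple module would be $\gamma$-finite. Hence $L$ is the only non-$\gamma$-finite composition factor of $TL$, and it occurs once. Since $E$ is surjective on $TL$, this module has no nonzero $\gamma$-finite quotient. This proves (7.4).

Next we show that $U$ is semisimple of sign $\sigma+1$. Let $W\in\mathcal O$ be $\gamma$-finite, and apply the computation proving (7.2) to $Y=C(\mathfrak r,W)$. Since $\tau$ acts on $W$, it gives
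$$H(\mathfrak m,W)_\mu\cong H(\mathfrak m,W)_{\tau\cdot\mu}[1]\qquad\text{for }k\le-2.$$
For $k=-1$ the homology vanishes, since $F:Y_{\mu+\gamma}\to Y_\mu$ is bijective. By Lemma 2.1(c), the sign of $W$ can therefore be tested either on the weights with $k\ge0$ or on those with $k\le-2$.

By (7.2), the classes of $TL$ in weights with $k\ge0$ have sign $\sigma+1$. By (7.3), so do the classes of $(TL)^\vee$ in weights with $k\le-2$. The long exact sequences of (7.4) and its dual now show that $U$ and $U^\vee$ have sign $\sigma+1$. So $U$ is semisimple by Lemma 4.2.

Finally, (7.4) and (7.1) give a triangle
$$K_{\tau\beta}(L)\to K_{\tau\beta}(U)[1]\to K_\beta(L)[2].$$
All three terms have the same sign, so the first map is injective on $H(\mathfrak m',-)$. The first two terms are semisimple by induction. Lemma 4.3 gives
$$K_{\tau\beta}(U)[1]\cong K_{\tau\beta}(L)\oplus K_\beta(L)[2].\tag{7.5}$$
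Hence $K_\beta(L)$ is semisimple. ∎

This proves Theorem B(1) and (3) for root vectors. Taking dimensions in Lemma 7.2 and using semisimplicity proves Theorem B(4).

## 8. Arbitrary square-zero elements

**Normal form** (compare [CS]). On the natural module $V$ of $\mathfrak g$ we have $x^2=0$, so $I=\operatorname{im}x\subset\ker x$. In types B and D, $I$ is isotropic and $\ker x=I^\perp$. By the Bruhat decomposition, conjugation by the even Borel subgroup makes $I$ and $\ker x$ coordinate subspaces.

The element $x$ is determined by the odd isomorphism $V/\ker x\to I$. In types B and D it is determined by one component $I_{\bar0}^*\to I_{\bar1}$. The stabilizer of these subspaces in the Borel subgroup acts on the sources and targets of the relevant components through independent Borel subgroups. A second application of the Bruhat decomposition makes their matrices monomial.

So $x$ is conjugate to $x_1+\dots+x_r$, where $x_k\in\mathfrak g_{\beta_k}$ and the $\beta_k$ involve disjoint pairs of coordinates. The torus preserves this form, so conjugation by $\exp\mathfrak n_{\bar0}$ suffices. This group acts on $L$. We may therefore assume that $x$ has this form, with
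$$\operatorname{ht}\beta_1<\dots<\operatorname{ht}\beta_r.$$
Then $\mathfrak g_x$ is the subalgebra obtained by deleting all $2r$ coordinates. The case $x=0$ is trivial.

**Lemma 8.1.** *Let $N$ be a subquotient of $L$ for the action of $\mathfrak h$ and all the $x_k$. If $x_1$ is acyclic on $N$, then so is $x$.*

*Proof.* Let $xv=0$, and let $v_0$ be the component of $v$ of least height. Then $x_1v_0=0$, so $v_0=x_1w$ for a weight vector $w$. The cycle $v-xw$ is zero or has strictly greater least height. Only finitely many heights in $L$ exceed a given number, so repeating this reduces $v$ to zero. ∎

**End of the proof of Theorem B.** We use induction on $r$. Put $x'=x-x_1$. Let $y_1$, $h_1$, $\mathfrak g'$ and $K=\bigoplus K^q$ be attached to $\beta_1$. Then $x'\in\mathfrak g'$ and $[x,y_1]=h_1$, so $DS_x(L)=DS_x(K)$.

Let $H^q$ be the $x_1$-cohomology at $K^q$. By Proposition 7.3, $\bigoplus H^q$ is a finite sum of simple modules of one sign. Its weights lie in one coset. By induction, $\bigoplus DS_{x'}(H^q)$ is a finite sum of simple $\mathfrak g_x$-modules of one sign.

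Filter $K$ by the $\mathfrak g'$-submodules
$$G_q=\bigoplus_{p<q}K^p\ \oplus\ \ker(x_1|_{K^q}).$$
The operator $x_1$ is acyclic on $G_q$ for $q\ll0$, on $K/G_q$ for $q\gg0$, and on the kernel of the surjection $G_q/G_{q-1}\to H^q$. By Lemma 8.1, $x$ is acyclic on these as well. Hence $DS_x(G_q)=0$ for $q\ll0$, and $DS_x(G_q)=DS_x(L)$ for $q\gg0$. There are also periodic exact sequences of $\mathfrak g_x$-modules
$$\cdots\to DS_x(G_{q-1})\to DS_x(G_q)\to DS_{x'}(H^q)\to\Pi DS_x(G_{q-1})\to\cdots.$$

Suppose inductively that $DS_x(G_{q-1})\cong\bigoplus_{p<q}DS_{x'}(H^p)$. The connecting maps then go between semisimple modules of opposite signs, so they vanish. The resulting short exact sequence splits, because Lemma 4.1 gives $\operatorname{Ext}^1(S,S')=0$ for simple modules of the same sign. Therefore
$$DS_x(L)\cong DS_{x'}DS_{x_1}(L).$$

This proves semisimplicity and part (2). The shifts $\theta$ add, and they all vanish for integral weights, which proves (3). Purity follows because $S$ and $\Pi S$ have opposite signs. ∎

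## 9. Proof of Proposition C

McLarnan and Warrington [MW, Theorem 1] proved that the Kazhdan–Lusztig coefficient $\mu_{KL}(u,w)$ equals $4$ for
$$u=4321098765,\qquad w=9467182350\qquad\text{in }S_{10}.$$
Regard these words as $z$-coordinates of weights of $\mathfrak{gl}(10)$. By the Kazhdan–Lusztig theorem,
$$\dim H_1(\mathfrak m,L(w))_u=\dim\operatorname{Ext}^1(\Delta(u),L(w))=4.$$

Take $\mathfrak g=\mathfrak{gl}(11|1)$, with coordinates $\delta,\varepsilon_0,\dots,\varepsilon_{10}$. Let $L_u$ and $L_w$ be simple modules whose highest weights have $z$-coordinates $(10,10,u)$ and $(10,10,w)$. Call the first of these weights $\nu$. The two weights differ by an element of the root lattice of $\mathfrak{gl}(10)$. So the weight $\nu$ part of $C(\mathfrak m,L_w)$ is the corresponding complex for $\mathfrak{gl}(10)$, and $\dim H_1(\mathfrak m,L_w)_\nu=4$.

Let $D_i$ be the Duflo–Serganova functor for the root $\varepsilon_i-\delta$. The highest weight vector of $L_u$ is killed by $\mathfrak g_{\varepsilon_0-\delta}$, since $\nu$ is orthogonal to the simple isotropic root $\delta-\varepsilon_0$. It is not a boundary, so $D_0L_u\ne0$. Since $10>4>3$, Case 1 of Proposition 7.3 gives $D_2L_u\cong D_1L_u\cong D_0L_u\neq0$.

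Now take $\beta=\varepsilon_3-\delta$ and $\gamma=\varepsilon_2-\varepsilon_3$. Since $4<6$, Case 3 applies to $L_w$. Since $3>2$, the weight $\nu$ is $\gamma$-dominant. So the classes of $TL_w$ and $L_w$ in weight $\nu$ have opposite signs.

The long exact sequence of (7.4) therefore embeds $H_1(\mathfrak m,L_w)_\nu$ in $H_0(\mathfrak m,U)_\nu$. Hence the semisimple module $U$ contains at least four copies of $L_u$, up to parity. By (7.5),
$$\Pi D_2U\cong D_2L_w\oplus D_3L_w .$$
Some simple module occurs at least four times on the left, and so at least twice in $D_2L_w$ or in $D_3L_w$. ∎

## References

- [AS] H. H. Andersen, C. Stroppel, *Twisting functors on $\mathcal O$*, Represent. Theory 7 (2003).
- [Ba] H. Bao, *Kazhdan–Lusztig theory of super type D and quantum symmetric pairs*, Represent. Theory 21 (2017).
- [BW] H. Bao, W. Wang, *A new approach to Kazhdan–Lusztig theory of type B via quantum symmetric pairs*, Astérisque 402 (2018).
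- [BB] A. Beilinson, J. Bernstein, *Localisation de $\mathfrak g$-modules*, C. R. Acad. Sci. Paris 292 (1981).
- [BK] J.-L. Brylinski, M. Kashiwara, *Kazhdan–Lusztig conjecture and holonomic systems*, Invent. Math. 64 (1981).
- [BLW] J. Brundan, I. Losev, B. Webster, *Tensor product categorifications and the super Kazhdan–Lusztig conjecture*, arXiv:1310.0349.
- [CLW1] S.-J. Cheng, N. Lam, W. Wang, *Super duality and irreducible characters of ortho-symplectic Lie superalgebras*, Invent. Math. 183 (2011).
- [CLW2] S.-J. Cheng, N. Lam, W. Wang, *The Brundan–Kazhdan–Lusztig conjecture for general linear Lie superalgebras*, Duke Math. J. 164 (2015).
- [CMW] S.-J. Cheng, V. Mazorchuk, W. Wang, *Equivalence of blocks for the general linear Lie superalgebra*, arXiv:1301.1204.
- [CW] S.-J. Cheng, W. Wang, *Dualities and Representations of Lie Superalgebras*, AMS, 2012.
- [CPS] E. Cline, B. Parshall, L. Scott, *Abstract Kazhdan–Lusztig theories*, Tohoku Math. J. 45 (1993).
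- [CM] K. Coulembier, V. Mazorchuk, *Primitive ideals, twisting functors and star actions for classical Lie superalgebras*, J. reine angew. Math. 718 (2016).
- [CS] K. Coulembier, V. Serganova, *Homological invariants in category $\mathcal O$ for the general linear superalgebra*, arXiv:1501.01145.
- [GH] M. Gorelik, Th. Heidersdorf, *Semisimplicity of the DS functor for the orthosymplectic Lie superalgebra*, Adv. Math. 394 (2022).
- [GHSS] M. Gorelik, C. Hoyt, V. Serganova, A. Sherman, *The Duflo–Serganova functor, vingt ans après*, arXiv:2203.00529.
- [HW] Th. Heidersdorf, R. Weissauer, *Cohomological tensor functors on representations of the general linear supergroup*, arXiv:1406.0321.
- [HPS] C. Hoyt, I. Penkov, V. Serganova, *Integrable $\mathfrak{sl}(\infty)$-modules and category $\mathcal O$ for $\mathfrak{gl}(m|n)$*, J. London Math. Soc. 99 (2019).
- [JMW] D. Juteau, C. Mautner, G. Williamson, *Parity sheaves*, J. Amer. Math. Soc. 27 (2014).
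- [MW] T. McLarnan, G. Warrington, *Counterexamples to the 0-1 conjecture*, arXiv:math/0209221.
- [Sch] S. Schmidt, *Beyond finite dimensions: Duflo–Serganova cohomology, the formal superdimension, and a Kac–Wakimoto theorem for unitarizable supermodules*, arXiv:2611.20729.
- [So1] W. Soergel, *$\mathfrak n$-cohomology of simple highest weight modules on walls and purity*, Invent. Math. 98 (1989).
- [So2] W. Soergel, *Kategorie $\mathcal O$, perverse Garben und Moduln über den Koinvarianten zur Weylgruppe*, J. Amer. Math. Soc. 3 (1990).
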